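\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\fh}{\mathfrak h}
\newcommand{\la}{\lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}\newcommand{\one}{\mathbf 1}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}

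\title[The butterfly effect in the Hubbard model]
{The butterfly effect in the weakly coupled Hubbard model: kinetic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hubbard model on $\Z^d$, $d\ge2$, at infinite temperature and with a small coupling $\la$, and expand a Heisenberg-evolved fermion in Majorana monomials. The generating function of this expansion is an out-of-time-order correlator. We prove that it is $\la^c$-close to a solution of a kinetic equation of Fisher--KPP type for all $t\le c\la^{-2}\ln\la^{-1}$. It follows that on this interval, whose length is optimal up to the constant $c$, the size of the operator grows as $e^{\Lambda\la^2t}$ with a Lyapunov exponent $\Lambda>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}
In 2016 Stanford \cite{St} and Aleiner, Faoro and Ioffe \cite{AFI} proposed that chaos in a weakly interacting many-body system obeys a kinetic equation of its own. We first describe the objects of their theory for the Hubbard model.
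\smallskip

\noindent{\it The model.}
Let $c_{x\sigma}$, $x\in\Z^d$, $\sigma\in\{\uparrow,\downarrow\}$, be fermionic annihilation operators, $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$, and
\begin{equation}\label{H}
H=-\sum_{|x-y|=1}\sum_\sigma c^*_{x\sigma}c_{y\sigma}
+\la\sum_x\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big),
\end{equation}
where $d\ge2$ and $0<\la\le1/2$. The Heisenberg dynamics $\cU_tA=e^{itH}Ae^{-itH}$ exists in infinite volume as a strongly continuous group of automorphisms of the CAR algebra, see \cite{NSY}. It preserves the normalised trace $\tr$, which is the state of infinite temperature. So $\cU_t$ is unitary in the completion $\cF$ of the algebra in the norm $\|A\|^2=\tr A^*A$.

Set $b_{x\sigma}=i^{x_1+\dots+x_d}c_{x\sigma}$ and introduce the Majorana operators
$$
\gamma_{x1}=b_{x\uparrow}+b^*_{x\uparrow},\qquad \gamma_{x2}=i(b^*_{x\uparrow}-b_{x\uparrow}).
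$$
Define $\gamma_{x3},\gamma_{x4}$ in the same way from $b_{x\downarrow}$. The ordered products $\gamma_S=\prod_{a\in S}\gamma_a$ over finite sets $S\subset\Z^d\times\{1,2,3,4\}$ form an orthonormal basis of $\cF$.
\smallskip

\noindent{\it Operator growth.}
Let us evolve one Majorana operator at the origin:
$$
\psi(t)=\cU_t\gamma_{01}=\sum_S\psi_S(t)\gamma_S .
$$
The numbers $|\psi_S(t)|^2$ define a probability $\mathbf P_t$ on the sets $S$, with expectation $\mathbf E_t$. The random variable $|S|$ is called the {\it size} of $\psi(t)$. Only odd sizes occur, and therefore
\begin{equation}\label{otoc}
\sum_a\|\gamma_a\psi(t)+\psi(t)\gamma_a\|^2=4\,\mathbf E_t|S|.
\end{equation}
For a function $\phi_0$ on $\R^d$ with $|\phi_0|\le1$ we define the {\it echo}
\begin{equation}\label{echo}
\cE(t;\phi_0)=\mathbf E_t\prod_{(x,m)\in S}\phi_0(\la^2x).
\end{equation}
To explain the name, let $\phi_0$ be real and let $\pi$ be the automorphism which multiplies the $\gamma_{xm}$ by independent random signs with means $\phi_0(\la^2x)$. Then $\cE$ is the average of $\tr(\gamma_{01}\,\cU_{-t}\pi\,\cU_t\gamma_{01})$: we evolve forward, perturb, and evolve back. Both \eqref{otoc} and \eqref{echo} are out-of-time-order correlators. The {\it butterfly effect} is the assertion that the size, and with it the sensitivity of the echo to a weak perturbation, grows exponentially in time. For $\la=0$ the size stays equal to one.

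Physical works on this question are numerous. By summing ladder diagrams, Stanford \cite{St} obtained a linear integral equation whose top eigenvalue is the Lyapunov exponent. In \cite{AFI} a nonlinear kinetic equation was derived which also describes saturation and spreading in space; see also \cite{GSS}. For the size distribution in the SYK model see \cite{RSS}. These derivations are formal. Exact results are available for random circuits \cite{NVH}. For a fixed local Hamiltonian, the rigorous real-time results known to us are upper bounds of Lieb--Robinson type, see the review \cite{CLY}.

The closest mathematical works on weak coupling deal with ordinary, time-ordered correlations. Lukkarinen and Spohn \cite{LS} proved kinetic damping of the equilibrium covariance for the lattice NLS equation, for $d\ge4$ and small $\la^2t$. Madsen, Nam, Spohn and Tran \cite{MNST} proved kinetic damping for weakly interacting lattice fermions. Deng and Hani \cite{DH} derived the wave kinetic equation from NLS on any fixed interval of kinetic time on which its solution is smooth. We know of no proof of the predictions of \cite{St,AFI}, or of exponential operator growth, for a non-random short-range lattice Hamiltonian. Below we give such a proof for \eqref{H}.

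\subsection{The results}
For $k\in\T^d$ denote
$$
\omega(k)=2\sum_{j=1}^d\sin k^j,\qquad v(k)=\nabla\omega(k).
$$
On the set $\{k_1+k_2+k_3=k\}$ consider the function and the measures
\begin{equation}\label{mue}
\begin{gathered}
\Omega=\omega(k_1)+\omega(k_2)+\omega(k_3)-\omega(k),\\
\mu_k^\eps=\frac12\,\frac{\eps\,dk_1dk_2}{\Omega^2+\eps^2}
=\Big(\frac14\int_\R e^{-\eps|t|-it\Omega}dt\Big)dk_1dk_2 .
\end{gathered}
\end{equation}
We write $|\cdot|_\alpha$ for the H\"older norm of exponent $\alpha=1/30$.
\medskip

\noindent{\bf Theorem A.}
{\it As $\eps\to0$, the measures $\mu^\eps_k$ converge weakly to a measure $\mu_k=\frac\pi2\delta(\Omega)dk_1dk_2$, symmetric in $k_1,k_2,k_3$. There are $C$ and $L$, independent of $k$, such that:

a) for smooth $\Phi(k_1,k_2,k_3)$,
$$
\Big|\int e^{-it\Omega}\Phi\,dk_1dk_2\Big|\le\frac{C\|\Phi\|_{C^L}}{\lan t\ran^{5/4}},\qquad
|\mu_k^\eps(\Phi)-\mu_k(\Phi)|\le C\eps^{1/4}\|\Phi\|_{C^L};
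$$

b) the distribution of $k_1$ under $\mu_k$ has full support, and has a density whose norm in $L^{3/2}(\T^d)$ is at most $C$;

c) $\mu_k\{|v(k_1)-v(k_2)|<\eta\}\le C\eta^{1/12}$;

d) the function $k\mapsto\mu_k(\Phi)$ has H\"older norm at most $C|\Phi|_\alpha$.}
\medskip

In particular the total mass $\nu(k)=\mu_k(1)$ is continuous and positive. Now consider the following kinetic equation for $\phi(\tau,X,k)$, $X\in\R^d$:
\begin{equation}\label{KE}
\partial_\tau\phi=v(k)\cdot\nabla_X\phi+\int(\phi_1\phi_2\phi_3-\phi)\,d\mu_k,\qquad\phi|_{\tau=0}=\phi_0,
\end{equation}
where $\phi_j=\phi(\tau,X,k_j)$. It is an equation of Fisher--KPP type, as predicted in \cite{AFI}. It describes the generating function of a branching process in which a particle with momentum $k$ flies with velocity $v(k)$ and splits into three with intensity $\mu_k$.
\medskip

\noindent{\bf Theorem B (Main theorem).}
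{\it There are $c,C>0$, depending only on $d\ge2$, with the following property. Let $\phi_0:\R^d\to\C$ satisfy $|\phi_0|\le1$ and $|\phi_0|_\alpha\le\la^{-c}$, and let $\phi$ be the solution of \eqref{KE}. Then}
$$
\Big|\cE(t;\phi_0)-\int\phi(\la^2t,0,k)\,dk\Big|\le C\la^c
\qquad\text{for}\quad0\le t\le c\la^{-2}\ln\la^{-1}.
$$

The solution $\phi\equiv1$ of \eqref{KE} is unstable. The linearisation around it, on functions of $k$, is the analogue of Stanford's operator:
$$
(\cM u)(k)=\int\big(u(k_1)+u(k_2)+u(k_3)-u(k)\big)\,d\mu_k .
$$
We show in Section \ref{s_kin} that $\cM$ has a positive eigenfunction with an eigenvalue $\Lambda>0$. So $m(\tau):=\int e^{\tau\cM}1\,dk$ lies between two positive multiples of $e^{\Lambda\tau}$.
\medskip

\noindent{\bf Theorem C.}
{\it There are $c,C>0$, depending only on $d\ge2$, such that for $\tau=\la^2t\in[0,c\ln\la^{-1}]$:

a) $\ |1-\cE(t;1-\epsilon)-\epsilon\, m(\tau)|\le C(\epsilon^2e^{2\Lambda\tau}+\la^c)$ for $0<\epsilon\le1$;

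b) $\ \mathbf P_t\big\{\big|\ln|S|-\Lambda\tau\big|>y\big\}\le C(e^{-cy}+\la^c)$ for $y\ge0$;

c) the sum \eqref{otoc} is at least $C^{-1}e^{\Lambda\tau}$.}
\medskip

Our method comes from the work of Dymov and Kuksin \cite{DK} on the damped/driven NLS equation. They decompose a solution in Wiener chaoses and study its second order truncation, the {\it quasisolution}. Over a time step which is long microscopically and short kinetically, the increment of the quasisolution is almost uncorrelated with the past. Its second moments tend to integrals over the resonant surface, and adding up the steps gives the kinetic equation.

Here the decomposition by size plays the role of the chaos decomposition, and we follow the same plan. Two additions let us treat the exact solution. First, we restart the quasisolution at every step and use unitarity, so that the errors only add up. Second, at every step we discard the small part of the operator in which two Majorana factors are on a collision course. This replaces the dissipation and the noise of \cite{DK} as the reason why an increment forgets the past.

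Several tools are borrowed from elsewhere. The halving argument of Lemma \ref{l_dyson} belongs to rough path theory \cite{Ly}. We know its use for Dyson series from the work of Black, Drogin and Hern\'andez \cite{BDH} on the Anderson model; see also \cite{GS}. Removing recollisions step by step goes back to works on the random Schr\"odinger equation \cite{EY,He} and on hard spheres at equilibrium \cite{BGSS}; wave packets are used for this purpose in \cite{He}.

Sections \ref{s_series}--\ref{s_mom} are preparatory. Quasisolutions are studied in Sections \ref{s_quasi} and \ref{s_proofs}, and Theorems B and C are proved in Section \ref{s_main}. Theorem A and the results of Section \ref{s_mom} are proved in Sections \ref{s_A} and \ref{s_wp}.

\subsection{Conclusions}
$\bullet$ For every fixed small $\la$ the size of $\psi(t)$ grows exponentially, with the exponent $\Lambda\la^2$, until it reaches a power of $\la^{-1}$.

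$\bullet$ The time interval is optimal up to the value of $c$. Indeed, the Lieb--Robinson bound gives $\mathbf E_t|S|\le C(1+t)^d$, so exponential growth has to stop before a time $C\la^{-2}\ln\la^{-1}$.

$\bullet$ For the mean size \eqref{otoc} we prove only the lower bound. Our estimates do not exclude that sets $S$ of total probability $\la^c$ give a larger contribution to it. The two-sided statements concern the echo and the distribution of the size. We do not treat finite temperatures.

\subsection{Notation}
Constants depend only on $d$, and $\la$ is assumed small. We write $\lan t\ran=(1+t^2)^{1/2}$, and $dk$ is the normalised measure on $\T^d=(\R/2\pi\Z)^d$. The Fourier transform is $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$. For vectors and operators, $O(\cdot)$ refers to the norm, and $O(\la^\infty)$ means $O(\la^m)$ for every $m$. The integer $L$ may increase from line to line.

In Section \ref{s_mom} we obtain an exponent $\kappa=\kappa(d)\in(0,1/10]$. With it we set
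\begin{equation}\label{param}
\rho=\la^{\kappa/2},\qquad\theta=\rho^{1/400},\qquad M=\theta^{-1/100}.
\end{equation}
These are, respectively, the minimal distance between particles, the maximal time step (both in kinetic units) and the maximal size.

\section{Decomposition of solutions in series in $\la$}\label{s_series}

\subsection{The equation in Fock space}
Let $\fh=\ell^2(\Z^d)\otimes\C^4$. We identify a product of $n$ distinct $\gamma_a$ with the normalised wedge product of the corresponding basis vectors of $\fh$. Then $\cF=\bigoplus\cF_n$, where $\cF_n$ is the space of antisymmetric tensors in $\fh^{\otimes n}$. We call the tensor variables {\it particles}, write $F_n$ for the components of $F\in\cF$, and set $\cF_{\le M}=\bigoplus_{1\le n\le M}\cF_n$.

For $\la=0$ we have $\dot b_{x\sigma}=\sum_j(b_{x+e_j,\sigma}-b_{x-e_j,\sigma})$. The coefficients are real, so each Majorana operator satisfies the same equation. Hence the free dynamics acts on every particle as the Fourier multiplier $U_t=e^{-it\omega(k)}$. We use the symbol $U_t$ for any number of particles and denote its generator by $\cL_0$. The one-particle kernel $G_t(x)$ is a product of Bessel functions, and by van der Corput's lemma
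\begin{equation}\label{disp}
\sup_x|G_t(x)|\le C\lan t\ran^{-d/3}.
\end{equation}

The interaction in \eqref{H} equals $-\frac\la4\sum_x\Gamma_x$ with $\Gamma_x=\gamma_{x1}\gamma_{x2}\gamma_{x3}\gamma_{x4}$. The commutator $[\Gamma_x,\gamma_S]$ equals $2\Gamma_x\gamma_S$ if $S$ has an odd number of points over $x$, and vanishes otherwise. So the interaction either replaces one factor at $x$ by the other three, or does the opposite. Left multiplication by $\gamma_a$ is the sum of a creation and an annihilation operator in $\cF$. Thus the generator of $\cU_t$ is $\cL_0+\la\cA$, where $\cA=\cA_++\cA_-$, $\cA_-=-\cA_+^*$, and
\begin{equation}\label{A+}
\cA_+F=\tfrac12c_n\Alt(J\otimes1)F,\qquad c_n^2=n\tbinom{n+2}3,\qquad F\in\cF_n .
\end{equation}
Here $\Alt$ is the projection on antisymmetric tensors. The isometry $J:\fh\to\cF_3$ has the form $J(\delta_x\otimes u)=\delta_x^{\otimes3}\otimes\iota u$, where $\iota$ is an isometry of $\C^4$ onto $\bigwedge^3\C^4$. All other one-particle operators below act trivially on $\C^4$. The operators $\cL_0$ and $\cA$ are bounded on each $\cF_n$, so $\cF_n$ lies in the domain of the generator.

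If $G\in\fh^{\otimes(n+2)}$ is antisymmetric in the first three variables and also in the remaining ones, then
\begin{equation}\label{wick}
c_n^2\Alt G=n\sum_{|T|=3}\pm\,\pi_TG .
\end{equation}
The sum is over subsets $T\subset\{1,\dots,n+2\}$, and $\pi_T$ moves the first three variables to the places in $T$. The term with $T=\{1,2,3\}$ is $nG$. We call it {\it direct}, and call the others {\it exchange terms}.

\subsection{The second order truncation}
Let $\cA_\pm(s)=U_{-s}\cA_\pm U_s$, and define $\cA(s)$ in the same way. Since
\begin{equation}\label{JUJ}
U_{-t}J^*U_tJ\quad\text{is the multiplier}\quad\int e^{-it\Omega}dk_1dk_2,
\end{equation}
Theorem A.a shows that $\|J^*U_tJ\|$ is integrable in $t$. Expanding the square, we get $\|\int U_{-s}J\xi(s)ds\|^2\le C\int\|\xi(s)\|^2ds$. Therefore
\begin{equation}\label{kato}
\Big\|\int\cA_+(s)F(s)\,ds\Big\|\le Cn^2\Big(\int\|F(s)\|^2ds\Big)^{1/2},\qquad F(s)\in\cF_{\le n}.
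\end{equation}
For an interval $I$ consider the terms of the Dyson series
$$
D_j(I)=\la^j\int_{s_1<\dots<s_j,\ s_i\in I}\cA(s_j)\cdots\cA(s_1)\,ds,\qquad D_j(t)=D_j([0,t]).
$$

\begin{lemma}\label{l_dyson}
If $F\in\cF_{\le M}$ and $0\le h\le\theta\la^{-2}$, then
$$
\big\|\cU_hF-U_h\big(1+D_1(h)+D_2(h)\big)F\big\|\le C\theta^{5/4}\|F\|.
$$
\end{lemma}

\begin{proof}
Fix an integer $m$. For $j\le m$ let $d_j(t)$ be the supremum of the norms of $D_j(I)$ on $\cF_{\le M+2(m-j)}$ over $|I|\le t$. Put $\beta=\la M^2$ and $\ell=\ln\la^{-1}$. We claim that
$$
d_j(t)\le C_m\beta^jt^{j/2}\ell^{j-1},\qquad t\le\la^{-2}.
$$
For $j=1$ this follows from \eqref{kato} and its adjoint. For $t\le1$ it follows from the bound $d_j(t)\le C_m(\beta t)^j$. Let $j\ge2$. Cutting $I$ in halves and using induction in $j$, we find
$$
d_j(t)\le2d_j(t/2)+\sum_{0<i<j}d_i(t/2)\,d_{j-i}(t/2)\le2d_j(t/2)+C_m\beta^jt^{j/2}\ell^{j-2}.
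$$
We iterate this until the length is below one, which takes at most $C\ell$ steps. Since $j/2\ge1$, the claim follows. In particular $d_j(h)\le C_m\theta^{0.45j}$.

By Duhamel's formula,
$$
\cU_hF=U_h\sum_{j<m}D_j(h)F+\la\int_0^h\cU_{h-s}\,\cA\,U_sD_{m-1}(s)F\,ds .
$$
As $\cU_t$ is unitary, the integral term is at most $C_m\la^{-1}\theta^{0.45(m-1)}\|F\|$. This is $O(\theta^2)\|F\|$ if $m=m(d)$ is large. The terms with $3\le j<m$ are $O(\theta^{1.35})\|F\|$.
\end{proof}

\section{The kinetic equation}\label{s_kin}

Let $E=\R^d\times\T^d$. For $z=(X,k)\in E$ we write $z^\tau=(X+\tau v(k),k)$. For a function on $E^n$ we set $\Phi^\tau(z_1,\dots,z_n)=\Phi(z_1^\tau,\dots,z_n^\tau)$. We understand \eqref{KE} in the integral form
\begin{equation}\label{mild}
\phi(\tau,z)=e^{-\nu\tau}\phi_0(z^\tau)+\int_0^\tau ds\,e^{-\nu s}\int\prod_{j=1}^3\phi\big(\tau-s,X+sv(k),k_j\big)\,d\mu_k,
\end{equation}
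where $\nu=\nu(k)$. For a function $\Phi$ on $E^3$ and $0\le\vt\le1$ define
\begin{equation}\label{B}
\begin{gathered}
(\cB_\vt\Phi)(X,k)=\int_0^\vt ds\int\Phi(z_1,z_2,z_3)\,d\mu_k,\\
z_j=\big(X+sv(k)+(\vt-s)v(k_j),\,k_j\big).
\end{gathered}
\end{equation}

\begin{proposition}\label{p_KE}
Let $\phi_0$ be a H\"older function on $E$ with $|\phi_0|\le1$. Then \eqref{mild} has a unique continuous solution with $|\phi|\le1$. It satisfies $|\phi(\tau)|_\alpha\le Ce^{C\tau}|\phi_0|_\alpha$ and, in the uniform norm,
\begin{equation}\label{euler}
\phi(\vt)=(1-\vt\nu)\phi_0^\vt+\cB_\vt(\phi_0^{\otimes3})+O(\vt^2).
\end{equation}
\end{proposition}

\begin{proof}
The right-hand side of \eqref{mild} preserves the bound $|\phi|\le1$, and on such functions it is a Lipschitz Volterra map in the uniform norm. So the Picard iterates converge and the solution is unique. By Theorem A.d the iterates satisfy
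$$
|\phi^{(m+1)}(\tau)|_\alpha\le C\lan\tau\ran|\phi_0|_\alpha+C\int_0^\tau\lan s\ran\,|\phi^{(m)}(\tau-s)|_\alpha\,ds,
$$
which gives the exponential bound by induction. Finally, \eqref{mild} implies $\phi(s)=\phi_0^s+O(s)$. Inserting this into \eqref{mild} gives \eqref{euler}.
\end{proof}

\begin{proposition}\label{p_lyap}
There are $\Lambda>0$ and a continuous function $u>0$ with $\cM u=\Lambda u$. The solution of \eqref{KE} with $\phi_0=1-\epsilon$, $0<\epsilon\le1$, satisfies
\begin{equation}\label{lyap}
0\le\epsilon e^{\tau\cM}1-(1-\phi)\le C\epsilon^2e^{2\Lambda\tau},\qquad0\le\phi\le C(\epsilon e^{\Lambda\tau})^{-c}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\cM=3K-\nu$, where $Ku(k)=\int u(k_1)\,d\mu_k$. By Theorem A.b and A.d, $K$ maps $L^3(\T^d)$ boundedly to $C(\T^d)$. It takes weakly convergent sequences to bounded, pointwise convergent ones, so it is compact in $L^3$. The positive compact operators $3(\Lambda+\nu)^{-1}K$, $\Lambda\ge0$, have a spectral radius which is continuous in $\Lambda$. It is at least $3$ for $\Lambda=0$, since then the operator multiplies constants by $3$, and it tends to zero as $\Lambda\to\infty$. So it equals one for some $\Lambda>0$.

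By the Krein--Rutman theorem, a positive spectral radius of a positive compact operator in $L^3$ is an eigenvalue with a non-negative eigenfunction. This gives a continuous $u\ge0$ with $\cM u=\Lambda u$. By Theorem A.b, $Ku>0$ everywhere, so $u>0$. The semigroup $e^{\tau\cM}$ preserves positivity. Hence
$$
C^{-1}e^{\Lambda\tau}\le e^{\tau\cM}1\le Ce^{\Lambda\tau}.
$$

The function $w=1-\phi$ takes values in $[0,1]$ and satisfies $\dot w=\cM w-q$ with $0\le q\le C\sup w^2$. So $w\le\epsilon e^{\tau\cM}1$, and Duhamel's formula gives the first estimate in \eqref{lyap}.

Let $c_1>0$ be a small constant, and let $\tau_1\ge0$ be the first time when $\epsilon e^{\Lambda\tau_1}\ge c_1$. By the first estimate, $\phi(\tau_1)\le r$ with a constant $r<1$. The function $r\exp(-(1-r^2)(\tau-\tau_1)\min\nu)$ is a supersolution, and \eqref{mild} is monotone on non-negative functions. So this function bounds $\phi$ for $\tau\ge\tau_1$. The second estimate follows.
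\end{proof}

\section{Limiting behaviour of second moments}\label{s_mom}

Fix a real $g\in C_c^\infty(\R^d)$ with unit $L^2$ norm. For $z=(X,k)\in E$ define
$$
g_z(x)=\la^{-d/2}g\Big(\frac{\la^2x-X}\la\Big)e^{ik\cdot x},\qquad(\cW f)(z)=\sum_x\overline{g_z(x)}f(x).
$$
Then $\cW$ is an isometry from $\ell^2(\Z^d)$ to $L^2(E)$. We apply it to all particles of a tensor. For a bounded function $\Phi$ on $E^n$ we set $\Op(\Phi)=\cW^*\Phi\cW$. Thus $\Op(1)=1$, $\|\Op(\Phi)\|\le\sup|\Phi|$, and $\Op(\Phi)\ge0$ if $\Phi\ge0$.

The next two lemmas are standard facts of semiclassical calculus. They are proved in Section \ref{s_wp}, together with Theorem \ref{t_split}. In both lemmas $|t|\le\la^{-2}$ and $\tau=\la^2t$.

\begin{lemma}\label{l_wp}
Up to operators of norm $O(\la^\infty)$, the kernel of $\cW U_t\cW^*$ is supported in $\{|z-z'^{\,\tau}|\le\la^{1/2}\}$, and the kernel of $U_t\cW^*$ is supported in $\{|\la^2x-X'-\tau v(k')|\le\la^{1/2}\}$.
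\end{lemma}

\begin{lemma}\label{l_calc}
There is $\kappa>0$ such that for functions $\Phi,\Psi$ on $E$
\begin{align*}
U_{-t}\Op(\Phi)U_t&=\Op(\Phi^\tau)+O(\la^\kappa|\Phi|_\alpha),\\
\Op(\Phi)\Op(\Psi)&=\Op(\Phi\Psi)+O(\la^\kappa|\Phi|_\alpha|\Psi|_\alpha).
\end{align*}
If $\Phi$ depends only on $X$ (only on $k$), then $\Op(\Phi)$ differs from multiplication by $\Phi(\la^2x)$ (from the Fourier multiplier $\Phi$) by $O(\la^\kappa|\Phi|_\alpha)$.
\end{lemma}

The basic object of this section is the {\it splitting operator}
$$
\cJ_h=\frac\la2\int_0^hU_{h-s}JU_s\,ds:\ \fh\to\cF_3,\qquad\|\cJ_h\|\le C\la h^{1/2}.
$$
The bound is proved in the same way as \eqref{kato}.

\begin{theorem}\label{t_split}
There is $\kappa>0$ such that for $h=\vt\la^{-2}$, $0\le\vt\le1$, and any H\"older function $\Phi$ on $E^3$,
$$
\cJ_h^*\Op(\Phi)\cJ_h=\Op(\cB_\vt\Phi)+O(\la^\kappa|\Phi|_\alpha).
$$
\end{theorem}

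From now on $\kappa\le1/10$ is an exponent for which Lemma \ref{l_calc} and Theorem \ref{t_split} hold. We also need the function
$$
\Sigma(k)=\frac14\int_0^\infty dt\int e^{-it\Omega}dk_1dk_2,\qquad2\operatorname{Re}\Sigma=\nu .
$$
The inner integral is $O(\lan t\ran^{-5/4})$ and its gradient in $k$ is $O(|t|)$. Hence $|\Sigma|_\alpha\le C$.

\section{Quasisolutions}\label{s_quasi}

In this section and the next, $0<\vt\le\theta$ and $h=\vt\la^{-2}$.

\subsection{Separated vectors}
For two points $z,z'\in E$ put $Y=X-X'$, $w=v(k)-v(k')$ and
$$
\delta_+=\min\Big\{|w|^4,\ \inf_{s\ge0}\frac{|Y+sw|}{1+s}\Big\},\qquad
\delta_0=\min\Big\{|w|^4,\ \inf_{s\in\R}\frac{|Y+sw|}{1+|s|}\Big\}.
$$
Both functions are Lipschitz on $E^2$, and $\delta_0\le\delta_+$. The function $\delta_+$ is small when the two particles will nearly meet in the future or have nearly equal velocities. It does not decrease under the forward free flow. The pairs which nearly met during the last step form the set
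$$
Z=\{|Y-sw|\le\rho/2\ \text{ for some }s\in[0,\vt]\}\subset\{\delta_0<2\rho\}.
$$

For $F\in\fh^{\otimes n}$, a set $B\subset E^2$ and $i\ne l$ denote
$$
\|F\|^{il}_B=\|\one_B(z_i,z_l)\,\cW F\|,\qquad\Delta_r(F)=\max_{i\ne l}\|F\|^{il}_{\{\delta_+<r\}},
$$
with $\Delta_r=0$ if $n=1$. Since $\cW$ is isometric, it suffices to transform the variables $i$ and $l$. So an operator acting on the other particles increases $\|F\|_B^{il}$ at most by the factor of its norm. Also $\Delta_r(\Alt F)\le\Delta_r(F)$.

Let $\Pi_r$ be the operator $\Op(\cdot)$ of the indicator of the set where $\delta_+(z_i,z_l)\ge r$ for all $i\neq l$. It is a contraction of each $\cF_n$, and
\begin{equation}\label{Pi}
\|(1-\Pi_r)F\|\le n\,\Delta_r(F),\qquad F\in\cF_n .
\end{equation}

\begin{lemma}\label{l_sep}
Let $\rho\le r'\le r-\la^{1/3}$, $0\le t\le\la^{-2}$ and $|\Phi|\le1$. The following relations hold up to errors $O(\la^\infty)\|F\|$, uniformly in $n$.

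i) $\Delta_{r'}(U_tF)\le\Delta_r(F)$, $\ \Delta_{r'}(\Op(\Phi)F)\le\Delta_r(F)$, and $\Delta_{r'}(\Pi_rF)=0$.

ii) $\|\one_{|x_i-x_l|\le1/\la}\,U_tF\|\le\Delta_\rho(F)$ and $\|U_hF\|^{il}_Z\le\Delta_\rho(F)$.

iii) If $F$ is supported in $\{x_i=x_l\}$ and $t\le h$, then $\|U_tF\|_{Z^c}^{il}=0$.
\end{lemma}

\begin{proof}
Write $F=\cW^*\cW F$ and apply Lemma \ref{l_wp} to the particles $i$ and $l$. It changes the arguments of $\delta_+$ by $O(\la^{1/2})$, which is much less than $\la^{1/3}$ and $\rho$. Now i) follows from the monotonicity of $\delta_+$. For ii), note that $\delta_+\ge\rho$ implies $|Y+sw|\ge\rho$ for all $s\ge0$. Assertion iii) is adjoint to the relation $\one_{x_i=x_l}U_{-t}\cW^*\one_{Z^c}=O(\la^\infty)$.
\end{proof}

Let $\frac32\rho\le r\le2\rho$. We call a vector $F\in\cF_{\le M}$ {\it $r$-separated} if $\|F\|\le2$ and $\Delta_r(F_n)\le\la^{10}$ for all $n$.

\subsection{Increments of the generating function}
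Let $D_1^+$ and $D_2^+$ be obtained from $D_1(h)$ and $D_2(h)$ by replacing every $\cA$ with $\cA_+$. The {\it quasisolution} which starts from $F\in\cF_n$ is
\begin{equation}\label{Q}
\cQ F=U_h\Op\Big(1-\vt\sum_{j=1}^n\Sigma(k_j)\Big)F+U_hD_1^+F+U_hD_2^+F .
\end{equation}
We extend $\cQ$ to $\cF_{\le M}$ by linearity. By \eqref{A+} and \eqref{kato},
\begin{equation}\label{D1}
\begin{gathered}
U_hD_1^+F=c_n\Alt(\cJ_h\otimes U_h)F,\\
\|D_j^+F\|\le C(M^2\theta^{1/2})^j\|F\|,\qquad j=1,2.
\end{gathered}
\end{equation}
For a function $\phi$ on $E$ with $|\phi|\le1$ define the generating function
$$
\cG(F;\phi)=\sum_n\lan F_n,\Op(\phi)^{\otimes n}F_n\ran .
$$

In the next three statements $F$ is $r$-separated. They say that the quasisolution is accurate, that it is again almost separated, and that its increments are those of the kinetic equation.

\begin{proposition}\label{p_acc}
$\|\cU_hF-\cQ F\|\le C\theta^{5/4}$.
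\end{proposition}

\begin{proposition}\label{p_sep}
$\|(1-\Pi_{r-\la^{1/4}})\cQ F\|\le C\theta^{5/4}$.
\end{proposition}

\begin{theorem}\label{t_incr}
Let $\phi$ solve \eqref{KE}, where $|\phi_0|\le1$ and $|\phi_0|_\alpha\le\rho^{-1}$. Then
\begin{equation}\label{incr}
|\cG(\cQ F;\phi_0)-\cG(F;\phi(\vt))|\le C\theta^{5/4}.
\end{equation}
Moreover, for $p=1000$,
\begin{equation}\label{moment}
\sum_nn^p\|(\cQ F)_n\|^2\le(1+C\theta)\sum_nn^p\|F_n\|^2+C\la .
\end{equation}
\end{theorem}

\section{Proofs of Propositions \ref{p_acc}, \ref{p_sep} and Theorem \ref{t_incr}}\label{s_proofs}

\subsection{Accuracy of the quasisolution}
We use Lemma \ref{l_dyson}. The operator $J^*$ only sees configurations with coinciding particles. So Lemma \ref{l_sep}.ii gives $\cA_-(s)F=O(\la^9)$ for $0\le s\le h$. All terms of $D_1(h)F$ and $D_2(h)F$ in which $\cA_-$ acts first are therefore $O(\la^5)$. Apart from $D_1^+F$ and $D_2^+F$, there remains the term
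$$
\la^2\int_{0<s'<s<h}\cA_-(s)\cA_+(s')F\,ds'ds .
$$
We test its $n$-th component against a unit vector $G\in\cF_n$. By \eqref{A+} and \eqref{wick} the integrand becomes
$$
-\frac n4\sum_T\pm\big\lan\pi_T(J\otimes1)U_sG,\ U_{s-s'}(J\otimes1)U_{s'}F_n\big\ran .
$$
The left vector is supported where the three particles in $T$ coincide. There are three cases.
\smallskip

\noindent{\it $T$ contains two indices bigger than $3$.}
These are two particles of $U_sF_n$, so the term is $O(\la^{10})$ by Lemma \ref{l_sep}.ii.
\smallskip

\noindent{\it $T$ contains exactly one index bigger than $3$,} say $T=\{1,2,4\}$.
Put $t=s-s'$. We claim that
\begin{equation}\label{two}
\|\one_{x_1=x_2=x_4}U_t(J\otimes1)\|\le\sup|G_t|^2\le C\lan t\ran^{-4/3}.
\end{equation}
Indeed, let $\Xi(x,y)$ be a function of the particle which splits and of particle $4$, the latter being already evolved. At the point $(y,y,x_3,y)$ we get $\sum_xG_t(y-x)^2G_t(x_3-x)\Xi(x,y)$. By unitarity in $x_3$, the squared norm equals $\sum_{x,y}|G_t(y-x)|^4|\Xi(x,y)|^2$. Now \eqref{disp} gives \eqref{two}.

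So the times $t\ge\la^{-1/2}$ contribute $O(\la^{1/6})$ to the double integral. If $t\le\la^{-1/2}$, then the $\ell^1$ norm of $G_t$ on $\{|x|>1/(2\la)\}$ is $O(\la^\infty)$, because $\cL_0$ has range one. Hence particle $4$ and the particle which splits were at distance at most $1/\la$ at time $s'$. The term is then $O(\la^{10})$ by Lemma \ref{l_sep}.ii.
\smallskip

\noindent{\it The direct term.}
By \eqref{JUJ} it acts on the first particle as the multiplier
$$
-\frac{n\la^2}4\int_0^h(h-t)\int e^{-it\Omega}dk_1dk_2\,dt=-n\vt\,\Sigma(k)+O(n\la^{1/2}).
$$
By Lemma \ref{l_calc} we may replace $\Sigma$ by $\Op(\Sigma)$ with an error $O(\la^\kappa)$. Since $G$ and $F_n$ are antisymmetric, we obtain the term with $\Sigma$ in \eqref{Q}.
\smallskip

All these errors sum to $O(M^5\la^\kappa)=O(\theta^2)$. Proposition \ref{p_acc} is proved. \qed

\subsection{New particles rarely collide}

\begin{lemma}\label{l_new}
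Let $\rho\le r'\le r-\la^{1/3}$ and $r\le2\rho$. For any $F\in\fh^{\otimes n}$ the tensor $F'=(\cJ_h\otimes U_h)F$ satisfies
$$
\Delta_{r'}(F')+\max_{i\le3<l}\|F'\|^{il}_{\{\delta_0<2\rho\}}\le C\big(\Delta_r(F)+\theta^4\|F\|\big).
$$
\end{lemma}

\begin{proof}
We call the particles $1,2,3$ of $F'$ new and the others old. For two old particles the estimate follows from Lemma \ref{l_sep}.i and the boundedness of $\cJ_h$.
\smallskip

\noindent{\it Two new particles.}
Choose $\chi$ on $E^2$ with $\one_{\delta_+<2\rho}\le\chi\le\one_{\delta_+<3\rho}$ and $|\chi|_\alpha\le C/\rho$. By Theorem \ref{t_split}, the squared seminorm is at most $(\sup\cB_\vt\chi+C\rho)\|F\|^2$. For two of the points $z_j$ in \eqref{B} we have $Y=(\vt-s)w$, so $\delta_+=\min\{|w|^4,(\vt-s)|w|\}$. Thus $\delta_+<3\rho$ implies that $|w|<(3\rho)^{1/4}$ or $\vt-s<(3\rho)^{3/4}$. By Theorem A.c, $\cB_\vt\chi\le C\rho^{1/48}\le C\theta^8$.
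\smallskip

\noindent{\it A new particle $i$ and an old particle $l$.}
Choose $\chi$ as above, with $\delta_0$ in place of $\delta_+$. Apply $\cW U_h$ to the old particle and regard its final state $z'$ as a parameter. Then apply Theorem \ref{t_split} to the function $\chi(z_i,z')$. The squared seminorm is at most
\begin{equation}\label{newold}
\int\big(\cB_\vt\chi(\cdot,z')\big)(z)\,P(dz,dz')+C\rho\|F\|^2 .
\end{equation}
Here $P$ is the joint distribution, under $\cW$, of the initial state $z$ of the splitting particle and of the final state $z'$ of the old one. Its total mass is $\|F\|^2$. By Lemma \ref{l_wp}, the $P$-measure of $\{|v(k)-v(k')|<\frac12\rho^{1/4}\}$ is at most $2\Delta_r(F)^2+O(\la^\infty)\|F\|^2$.

Let $(z,z')$ lie outside this set. If the splitting occurs at time $s$, its position relative to the old particle is
$$
Y(s)=X+sv(k)-X'+(\vt-s)v(k').
$$
The vector $Y(s)$ moves with speed at least $\frac12\rho^{1/4}$. So the times with $|Y(s)|<\rho^{1/2}$ have measure at most $4\rho^{1/4}$.

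Fix any other $s$, take a unit vector $e\perp Y(s)$, and put $w=v(k_i)-v(k')$. Suppose that $\delta_0(z_i,z')<3\rho$. Then either $|w|^4<3\rho$, or
$$
|Y(s)+uw|<6\rho(1+|u|)\quad\text{for some }u\in\R .
$$
In the second case $|u|\ge c\rho^{1/2}$, because $w$ is bounded and $|Y(s)|\ge\rho^{1/2}$. Then $|e\cdot w|\le C\rho^{1/2}$. In both cases $e\cdot v(k_i)$ lies in a fixed interval of length $C\rho^{1/4}$. Since $v(k)=(2\cos k^j)_j$, such $k_i$ form a set of Lebesgue measure at most $C\rho^{1/8}$. By Theorem A.b its $\mu_k$-measure is at most $C\rho^{1/24}$. So outside the excluded set the integrand in \eqref{newold} is $O(\theta^8)$, and the lemma follows.
\end{proof}

\noindent{\it Proof of Proposition \ref{p_sep}.}
We apply \eqref{Pi} to each term of \eqref{Q}. The first term contributes $O(\la^5)$ by Lemma \ref{l_sep}.i. The second contributes $O(M^4\theta^4)$ by \eqref{D1} and Lemma \ref{l_new}.

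For the third term, cut $[0,h]$ into $N_0=\lceil1/\theta\rceil$ equal intervals. Consider first the part of $D_2^+F$ in which both times lie in the same interval. Applying \eqref{kato} twice, we bound it by $CM^4\theta N_0^{-1/2}\le CM^4\theta^{3/2}$. The rest of $U_hD_2^+F$ is a sum of at most $N_0^2$ terms. Each is a composition of three free evolutions and two operators of the form $c_n\Alt(\cJ_{h'}\otimes U_{h'})$ with $h'=h/N_0$. We apply Lemmas \ref{l_sep}.i and \ref{l_new} five times, lowering $r$ by $5\la^{1/3}\le\la^{1/4}$ in total. These terms contribute $O(N_0^2M^6\theta^4)=O(\theta^{5/4})$. \qed

\subsection{Proof of Theorem \ref{t_incr}}
Let $R=\Op(\phi_0)$. Write the three terms of \eqref{Q} which lie in $\cF_n$ as $(\cQ F)_n=V^0_n+V^1_{n-2}+V^2_{n-4}$, where $V^j_m$ comes from $F_m$. Put $e_n=\|F_n\|^2+\|F_{n-2}\|^2+\|F_{n-4}\|^2$. We expand $\lan(\cQ F)_n,R^{\otimes n}(\cQ F)_n\ran$. Note that
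$$
\lan G,R^{\otimes n}G'\ran=\int\overline{\cW G}\cdot\cW G'\,\prod_j\phi_0(z_j).
$$
So for any pair $i\ne l$
\begin{equation}\label{disj}
|\lan G,R^{\otimes n}G'\ran|\le\|G\|^{il}_{Z^c}\|G'\|+\|G\|\,\|G'\|^{il}_Z ,
\end{equation}
and the same bound holds with $G$ and $G'$ interchanged on the left.
\smallskip

\noindent{\it Correlations of the increment with the past.}
By Lemma \ref{l_sep}.i--ii, $\|V_n^0\|_Z^{il}=O(\la^{10})$ for all pairs. By \eqref{wick}, each of $V^1_{n-2}$ and $V^2_{n-4}$ is a sum over $T$ of time integrals of vectors $U_{h-s}G$, where the particles of $G$ in $T$ coincide. By Lemma \ref{l_sep}.iii and \eqref{disj}, the products of $V_n^0$ with $V^1_{n-2}$ and with $V^2_{n-4}$ are $O(\la^5)$. By \eqref{D1}, the other products which contain $V^2_{n-4}$ are $O(\theta^{5/4})e_n$.
\smallskip

\noindent{\it The square of the increment.}
Let $F'=(\cJ_h\otimes U_h)F_n$. By \eqref{wick},
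$$
\lan V_n^1,R^{\otimes(n+2)}V_n^1\ran=n\sum_T\pm\lan\pi_TF',R^{\otimes(n+2)}F'\ran .
$$
In an exchange term choose $l\in T$ with $l>3$, and another index $i\in T$. Then $\|\pi_TF'\|^{il}_{Z^c}=O(\la^\infty)$ by Lemma \ref{l_sep}.iii. On the other hand, $\|F'\|_Z^{il}\le C(\la^{10}+\theta^4\|F_n\|)$. This follows from Lemma \ref{l_new} if $i\le3$, and from Lemma \ref{l_sep}.ii if $i>3$. By \eqref{disj} the exchange terms sum to $O(\theta^2)\|F_n\|^2+O(\la^5)$. The direct term is
$$
b_n=n\lan F_n,R_2\otimes R_0^{\otimes(n-1)}F_n\ran,\qquad R_0=U_{-h}RU_h,\quad R_2=\cJ_h^*R^{\otimes3}\cJ_h .
$$

\noindent{\it The square of $V_n^0$.}
In $V^0_n$ we may replace $\Op(1-\vt\sum_j\Sigma(k_j))$ by $(1-\vt\Op\Sigma)^{\otimes n}$, with an error $O(n^2\theta^2)$. So up to $O(n^2\theta^2)\|F_n\|^2$ this term equals
$$
a_n=\lan F_n,R_1^{\otimes n}F_n\ran,\qquad R_1=(1-\vt\Op\Sigma)^*R_0(1-\vt\Op\Sigma).
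$$

We have shown that
\begin{equation}\label{degree}
\lan(\cQ F)_n,R^{\otimes n}(\cQ F)_n\ran=a_n+b_{n-2}+O(\theta^{5/4})e_n+O(\la^5).
\end{equation}
We have $\|R_0\|\le1$, and both $R_1-R_0$ and $R_2$ are $O(\theta)$. By the antisymmetry of $F_n$,
$$
a_n+b_n=\lan F_n,(R_1+R_2)^{\otimes n}F_n\ran+O(n^2\theta^2)\|F_n\|^2 .
$$
Since $\la^\kappa|\phi_0|_\alpha\le\rho\le\theta^2$, Lemma \ref{l_calc}, Theorem \ref{t_split} and \eqref{euler} give
$$
R_1+R_2=\Op\big((1-\vt\nu)\phi_0^\vt+\cB_\vt(\phi_0^{\otimes3})\big)+O(\theta^2)=\Op(\phi(\vt))+O(\theta^2).
$$
Hence
\begin{equation}\label{ab}
a_n+b_n=\lan F_n,\Op(\phi(\vt))^{\otimes n}F_n\ran+O(\theta^{5/4})\|F_n\|^2 .
\end{equation}
Summing \eqref{degree} over $n\le M+4$, we get \eqref{incr}.

Now take $\phi_0\equiv1$, so that $\phi(\vt)\equiv1$. Then \eqref{degree} and \eqref{ab} become
$$
\|(\cQ F)_n\|^2=\|F_n\|^2-b_n+b_{n-2}+O(\theta^{5/4})e_n+O(\la^5),
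$$
with $0\le b_n\le Cn\theta\|F_n\|^2$. We multiply by $n^p$ and sum over $n$. Since $n((n+2)^p-n^p)\le Cn^p$ and $M^{p+1}\la^5\le\la$, we obtain \eqref{moment}. \qed

\section{The echo and the kinetic equation}\label{s_main}

We prove the following more general form of Theorem B.

\begin{theorem}\label{t_main}
There is $c>0$ with the following property. Let $f\in\fh$ be a unit vector and $0<\tau\le c\ln\la^{-1}$. Then there is $F\in\cF_{\le M}$ such that $\|\cU_{\tau/\la^2}f-F\|\le C\la^c$, and
$$
\big|\cG(F;\phi_0)-\lan f,\Op(\phi(\tau))f\ran\big|\le C\la^c
$$
for every solution of \eqref{KE} whose initial function $\phi_0$ on $E$ satisfies $|\phi_0|\le1$ and $|\phi_0|_\alpha\le\la^{-c}$.
\end{theorem}

\begin{proof}
Put $N=\lceil\tau/\theta\rceil$, $\vt=\tau/N$, $h=\vt\la^{-2}$ and $r_j=2\rho-2j\la^{1/4}$. For small $\la$ we have $r_N\ge\frac32\rho$. Let $P$ be the projection on $\cF_{\le M}$, and define
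$$
F^0=f,\qquad F^{j+1}=\Pi_{r_j-\la^{1/4}}\,P\,\cQ F^j .
$$
We show by induction that for $j\le N$ the vector $F^j$ is $r_j$-separated and
\begin{equation}\label{ind}
\|F^j-\cU_{jh}f\|\le Cj\theta^{5/4}.
\end{equation}
This is clear for $j=0$. Suppose that it holds up to some $j<N$. The operators $P$ and $\Pi_r$ do not increase the norm of any component. So \eqref{moment} gives $\sum_nn^p\|(\cQ F^j)_n\|^2\le Ce^{C\tau}$. Since $M^{-p}=\theta^{10}$, for small $c$ we get
$$
\|(1-P)\cQ F^j\|^2\le C\theta^{10}\la^{-Cc}\le\theta^4 .
$$
Together with Proposition \ref{p_sep} this yields
\begin{equation}\label{cut}
\|F^{j+1}-\cQ F^j\|\le C\theta^{5/4}.
\end{equation}
By Proposition \ref{p_acc} and the unitarity of $\cU_h$, we obtain \eqref{ind} for $j+1$. As $N\theta^{5/4}\le C\theta^{1/4}\ln\la^{-1}$ is small, $\|F^{j+1}\|\le2$. By the last relation in Lemma \ref{l_sep}.i, $F^{j+1}$ is $r_{j+1}$-separated. The induction is complete.

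If $c$ is small, Proposition \ref{p_KE} gives $|\phi(s)|_\alpha\le\rho^{-1}$ for all $s\le\tau$. By \eqref{cut} and \eqref{incr},
$$
\cG\big(F^{j+1};\phi(\tau-(j+1)\vt)\big)=\cG\big(F^j;\phi(\tau-j\vt)\big)+O(\theta^{5/4}).
$$
Summing over $j$, we get the theorem with $F=F^N$.
\end{proof}

\noindent{\it Proof of Theorem B.}
Take $f=\gamma_{01}$, and let $R$ be the multiplication by $\phi_0(\la^2x)$. Then $\cE(t;\phi_0)=\sum_n\lan\psi_n(t),R^{\otimes n}\psi_n(t)\ran$. Replacing $\psi(t)$ by the vector $F$ of Theorem \ref{t_main} costs $O(\la^c)$. After that, replacing $R$ by $\Op(\phi_0)$ costs $O(M\rho)$ by Lemma \ref{l_calc}. Finally,
$$
\lan f,\Op(\phi(\tau))f\ran=\int g(u)^2\phi(\tau,-\la u,k)\,du\,dk=\int\phi(\tau,0,k)\,dk+O(\la^\alpha\rho^{-1}),
$$
and $\la^\alpha\rho^{-1}$ is a positive power of $\la$ if we take $\kappa\le\alpha$, as we may. \qed
\smallskip

\noindent{\it Proof of Theorem C.}
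Assertion a) follows from Theorem B and the first estimate in \eqref{lyap}. For b) we use that $\cE(t;1-\epsilon)=\mathbf E_t(1-\epsilon)^{|S|}$. Taking $\epsilon=e^{-\Lambda\tau-y}$, we get from a)
$$
(1-e^{-1})\,\mathbf P_t\{|S|\ge e^{\Lambda\tau+y}\}\le1-\cE(t;1-\epsilon)\le C(e^{-y}+\la^c).
$$
For the lower tail we may assume $y\le\Lambda\tau$, since $|S|\ge1$. Take $\epsilon=\frac12e^{y-\Lambda\tau}$. Then $(1-\epsilon)^{1/(2\epsilon)}\ge\frac12$. By Theorem B and the second estimate in \eqref{lyap},
$$
\mathbf P_t\{|S|\le e^{\Lambda\tau-y}\}\le2\,\cE(t;1-\epsilon)\le C(e^{-cy}+\la^c).
$$
Assertion c) follows from \eqref{otoc} and b) with a fixed large $y$. For $\la$ bounded away from zero, Theorems B and C hold trivially after increasing $C$. \qed

\section{Proof of Theorem A}\label{s_A}

We use the variables $k_1=q/2+p$, $k_2=q/2-p$, $k_3=k-q$, where $q\in(0,2\pi)^d$ and $p\in\T^d$. With $a_j=\sin(q^j/2)$,
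$$
\Omega=\sum_{j=1}^d\Omega^j,\qquad\Omega^j=4a_j\cos p^j+2\sin(k^j-q^j)-2\sin k^j .
$$

\subsection{One coordinate}
Here we drop the index $j$. The functions $\Theta_\pm(q)=2\sin(k-q)\pm4\sin(q/2)$ satisfy
$$
\Theta_\pm'+\Theta_\pm'''=\pm\tfrac32\cos(q/2),\qquad\Theta_\pm''+\Theta_\pm''''=\mp\tfrac34\sin(q/2).
$$
So $[0,2\pi]$ splits into a bounded number of intervals, on each of which $\Theta_\pm'$ is monotone and one of the first four derivatives is bounded away from zero, uniformly in $k$. By van der Corput's lemma and the corresponding sublevel estimate \cite[Ch.~VIII]{Ste}, for any interval $I$ and any real $b$,
\begin{equation}\label{vdc}
\Big|\int_Ie^{-it\Theta_\pm}dq\Big|\le C|t|^{-1/4},\qquad\big|\{|\Theta_\pm-b|\le\eta\}\big|\le C\eta^{1/4}.
\end{equation}
By stationary phase, for $s>0$ and $n\in\Z$,
\begin{equation}\label{bessel}
\int e^{-is\cos p-inp}dp=\sum_\pm c_\pm(n)\,s^{-1/2}e^{\pm is}+O\big(\lan n\ran^Cs^{-1/2}\lan s\ran^{-1}\big),
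\end{equation}
where $c_\pm(n)$ are bounded. We claim that for $y\in\Z^3$
\begin{equation}\label{1d}
\Big|\int e^{-it\Omega-i(y_1k_1+y_2k_2+y_3k_3)}dk_1dk_2\Big|\le C\lan y\ran^C\lan t\ran^{-5/8}.
\end{equation}
We may assume $t\ge1$. Integrate in $p$ using \eqref{bessel} with $s=4at$. The region $a\le t^{-1/4}$ contributes at most $C\lan y\ran^Ct^{-1/2-1/8}$. In the region $a\ge t^{-1/4}$ the remainder in \eqref{bessel} contributes less. There the main terms have phases $\Theta_\pm$, and amplitudes whose supremum and variation are at most $C\lan y\ran t^{-3/8}$. So \eqref{vdc} gives \eqref{1d}.

\subsection{Assertions a)--d)}
{\it a)} Expand $\Phi$ in a Fourier series. For each harmonic the integral is a product of $d\ge2$ integrals \eqref{1d}. This gives the first estimate. By \eqref{mue}, $\mu_k^\eps(\Phi)$ then converges at the rate $\eps^{1/4}$. The measures $\mu_k^\eps$ are positive and have bounded mass, so they converge weakly.
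\smallskip

{\it b)} The density of $k_3=k-q$ under $\mu_k^\eps$ is
$$
\frac14\int_\R dt\,e^{-\eps|t|}\int e^{-it\Omega}dp .
$$
The times $|t|\le1$ give a bounded contribution. For $t\ge1$ we use \eqref{bessel} in each coordinate and bound the remainder by $Cs^{-3/5}$. The terms containing a remainder are $O(t^{-11/10}\prod_ja_j^{-3/5})$. The main terms are multiples of
$$
\prod_ja_j^{-1/2}\int_1^\infty e^{-\eps t}t^{-d/2}e^{-it\Theta}dt,\qquad\Theta=\sum_j\Theta_\pm(q^j)-\omega(k),
$$
with independent signs, and this integral is at most $C(1+|\ln|\Theta||)$. The times $t\le-1$ give the complex conjugate. By \eqref{vdc}, $\ln|\Theta|$ is bounded in $L^m(dq)$ for each $m<\infty$, uniformly in $k$. Also $\prod_ja_j^{-3/5}\in L^{8/5}$. So the densities are bounded in $L^{3/2}$, and this bound passes to the limit.

At a point $(k_1,k_2,k_3)=(\xi,k,-\xi)$ we have $\Omega=0$, and $\nabla\Omega\ne0$ if $v(\xi)\ne v(k)$. By the coarea formula such points lie in the support of $\mu_k$. The corresponding $\xi$ are dense in $\T^d$, so the distribution of $k_1$ has full support.
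\smallskip

{\it c)} The set in question lies in $B=\{|\cos k_1^1-\cos k_2^1|<\eta\}$, and $|B|\le C\eta^{1/2}$. Let $\varrho$ be the distribution of $\Omega^1$ under the Lebesgue measure, and let $\varrho_B\le\varrho$ be the part coming from $B$. By \eqref{1d} and the Hausdorff--Young inequality, $\varrho$ is bounded in $L^{5/2}(\R)$. Hence
$$
\|\varrho_B\|_{L^2}\le|B|^{1/6}\|\varrho\|_{L^{5/2}}^{5/6}\le C\eta^{1/12}.
$$
By \eqref{mue}, and by \eqref{1d} applied to the second coordinate,
$$
\mu_k^\eps(B)\le C\int|\hat\varrho_B(t)|\lan t\ran^{-5/8}dt\le C\eta^{1/12}.
$$
Since $B$ is open, the bound passes to the limit.
\smallskip

{\it d)} Let $w=v(k_1)-v(k_2)$, and let $\chi_\eta$ be a smooth dyadic partition of unity with $|w|\sim\eta$ on the support of $\chi_\eta$. By c), the map $\Phi\mapsto\mu_\cdot(\chi_\eta\Phi)$ has norm at most $C\eta^{1/12}$ between the uniform norms. The vector field $|w|^{-2}w\cdot(\nabla_{k_1}-\nabla_{k_2})$ sends $\Omega$ to $1$. Differentiate $\mu_k^\eps(\chi_\eta\Phi)$ in $k$ with $k_1,k_2$ fixed. When the derivative falls on the density, integrate by parts with this field. We find that the same map has norm at most $C\eta^{-2}$ from $C^1$ to Lipschitz functions. By interpolation its norm in $C^\alpha$ is at most $C\eta^{(1-\alpha)/12-2\alpha}$. For $\alpha=1/30$ the exponent is positive, so we can sum over $\eta$. The set $\{w=0\}$ has measure zero by c). \qed

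\section{Wave packets and second moments: proofs}\label{s_wp}

\subsection{Proof of Lemma \ref{l_wp}}
Writing $g$ as a Fourier integral, we get
$$
U_tg_z(x)=\la^{-d/2}e^{ik\cdot x-it\omega(k)}\,\tilde g\Big(\frac{\la^2x-X-\tau v(k)}\la\Big).
$$
The Fourier transform of $\tilde g$ is that of $g$ multiplied by
$$
\exp\big(-it(\omega(k+\la\xi)-\omega(k)-\la\xi\cdot v(k))\big).
$$
For $|t|\le\la^{-2}$ the functions $\tilde g$ form a bounded set in the Schwartz space. Summation by parts then gives
$$
|\lan g_z,U_tg_{z'}\ran|\le C_m\la^{-2d}\big(1+|z-z'^{\,\tau}|/\la\big)^{-m}\qquad\forall\,m .
$$
Both assertions follow from Schur's test. \qed

\subsection{Proof of Lemma \ref{l_calc}}
Let $\Phi$ be a smooth function on $E^n$, where $n=1$ or $3$. Write $\Phi=\sum_y\Phi_y(X)e^{-ik\cdot y}$ and set
$$
\Phi^\sharp=\sum_yT_y\,\Phi_y(\la^2x),\qquad(T_yf)(x)=f(x-y).
$$
For $n=1$ the matrix element of $\Op(\Phi)$ between $x+y$ and $x$ equals $\int g(u+\la y)g(u)\Phi_y(\la^2x-\la u)\,du$, and similarly for $n=3$. Therefore
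\begin{equation}\label{sharp}
\Op(\Phi)=\Phi^\sharp+O(\la\|\Phi\|_{C^L}).
\end{equation}
Next we use the identity $[b(\la^2x),T_y]=T_y\big(b(\la^2x+\la^2y)-b(\la^2x)\big)$. It gives
$$
\Phi^\sharp\Psi^\sharp=(\Phi\Psi)^\sharp+O(\la^2\|\Phi\|_{C^L}\|\Psi\|_{C^L}).
$$
On each particle $\cL_0=\sum_j(T_{e_j}-T_{-e_j})$, so the same identity also gives $[\Phi^\sharp,\cL_0]=\la^2(v\cdot\nabla_X\Phi)^\sharp+O(\la^4\|\Phi\|_{C^L})$. Integrating in time, we obtain
\begin{equation}\label{egorov}
U_{-t}\Phi^\sharp U_t=(\Phi^\tau)^\sharp+O(\la^2\|\Phi\|_{C^L}),\qquad|t|\le\la^{-2}.
\end{equation}
This proves the lemma for smooth functions, with errors $O(\la)$ times their $C^L$ norms.

A H\"older function, mollified at a scale $\eta$, changes by at most $C\eta^\alpha|\Phi|_\alpha$ and acquires a $C^L$ norm at most $C\eta^{-L}|\Phi|_\alpha$. All operators in the lemma are bounded by the uniform norms of the functions. So it remains to take for $\eta$ a small power of $\la$. \qed

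\subsection{Proof of Theorem \ref{t_split}}
Both $\cJ_h^*\Op(\Phi)\cJ_h$ and $\Op(\cB_\vt\Phi)$ are $O(\sup|\Phi|)$. By the same mollification, it suffices to bound their difference by a positive power of $\la$ when $\|\Phi\|_{C^L}\le1$.

By \eqref{sharp} we may replace $\Op(\Phi)$ by $\Phi^\sharp$. Put $\Phi_{[s]}=\Phi^{\vt-\la^2s}$. By \eqref{egorov}, $\Phi^\sharp U_{h-s}=U_{h-s}\Phi_{[s]}^\sharp+O(\la^2)$. We insert this in the right factor $\cJ_h$. The error is at most $C\|\cJ_h\|\la h\la^2\le C\la$. Thus
$$
\cJ_h^*\Op(\Phi)\cJ_h=\frac{\la^2}4\int_0^hds\int_{-s}^{h-s}dt\ U_{-s}\big[U_{-t}J^*U_t\Phi_{[s]}^\sharp J\big]U_s+O(\la).
$$
The range of $J$ is supported on the diagonal, and $U_{-t}J^*U_tT_yJ$ is a Fourier multiplier. So the operator in brackets is exactly $\Psi_{s,t}^\sharp$, where
$$
\Psi_{s,t}(X,k)=\int e^{-it\Omega}\,\Phi_{[s]}(X,k_1;X,k_2;X,k_3)\,dk_1dk_2 .
$$
Applying Theorem A.a to each harmonic $y$ of $\Phi_{[s]}$, we get $\|\Psi_{s,t}^\sharp\|\le C\lan t\ran^{-5/4}$. Hence we may extend the $t$-integral to $\R$ and insert the factor $e^{-\eps|t|}$, with a total error $O(\la^{1/2}+\eps^{1/4})$.

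By \eqref{mue}, the $t$-integral together with the factor $1/4$ becomes $(\Psi_s^\eps)^\sharp$, where
$$
\Psi^\eps_s(X,k)=\int\Phi_{[s]}(X,k_1;X,k_2;X,k_3)\,d\mu_k^\eps .
$$
This function is smooth, and the norms of it which enter \eqref{sharp} and \eqref{egorov} are $O(\eps^{-C})$. So
$$
U_{-s}(\Psi_s^\eps)^\sharp U_s=\Op\big((\Psi_s^\eps)^{\la^2s}\big)+O(\la\eps^{-C}).
$$
By Theorem A.a, replacing $\mu_k^\eps$ by $\mu_k$ changes the function under $\Op$ by $O(\eps^{1/4})$ in the uniform norm. After this replacement, $\la^2\int_0^hds$ of that function is $\cB_\vt\Phi$, see \eqref{B}. The total error is $O(\la^{1/2}+\eps^{1/4}+\la\eps^{-C})$, and we take for $\eps$ a small power of $\la$. \qed

\end{document}
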